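\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\rem}{\medskip\noindent\textbf{Remark} }

\title[Stable bundles under conifold transitions]{Existence and rigidity of stable bundles under conifold transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first prove that a stable bundle on a K\"ahler Calabi-Yau threefold can be carried through a conifold transition once it is trivial on enough disjoint $(-1,-1)$-curves. The bound on the number of curves depends on the dimension of the moduli space of the bundle, and it is sharp. Then we compute the obstruction to carrying a bundle through a prescribed transition. It is a logarithmic one-form on the moduli space, whose residues are the coefficients of Friedman's relation. As applications we carry anomaly-free bundles from the quintic to connected sums of $S^3\times S^3$, and we count the rigid $SU(2)$ instantons on these manifolds that come from null-correlation bundles.
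\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of which holomorphic vector bundles on a Calabi-Yau threefold survive a conifold transition.

Reid \cite{Reid} suggested that the many families of Calabi-Yau threefolds become connected if one admits non-K\"ahler manifolds and allows the following operation of Clemens and Friedman \cite{Fr1}\cite{Fr2}. Throughout, $\hat X$ is a simply connected compact K\"ahler threefold with trivial canonical bundle, and $C_1,\dots,C_k$ are disjoint smooth rational curves in $\hat X$ with normal bundle $\OO(-1)^{\oplus2}$. Contracting them gives a map $\pi:\hat X\to X_0$ to a threefold with $k$ nodes. The smoothings $X_t$ of $X_0$ are governed by the space of relations
\[
\Lambda=\Big\{\lambda\in\CC^k:\ \sum_i\lambda_i[C_i]=0\ \text{in }H_2(\hat X,\CC)\Big\}.
\]
When the curves span $H_2(\hat X,\mathbb Q)$ one has $b_2(X_t)=0$. For example, lines on a quintic lead to connected sums of copies of $S^3\times S^3$.

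Fu, Li and Yau \cite{FLY} constructed balanced metrics on $X_t$. Chuan \cite{Ch} then considered a stable bundle $\E$ on $\hat X$ with $c_1(\E)=0$ which is trivial near the curves. He proved that \emph{if} the pair $(X_0,\pi_*\E)$ can be smoothed to pairs $(X_t,\E_t)$, then $\E_t$ has a Hermitian-Yang-Mills (HYM) metric for small $t$. Collins, Picard and Yau \cite{CPY} obtained the same conclusion for the tangent bundle, where the family $\E_t$ comes for free.

For other bundles the smoothability of the pair has remained a hypothesis. It is a serious one. If $b_2(X_t)=0$, then $X_t$ has no nontrivial line bundle, so the usual constructions of bundles by monads or extensions do not deform to $X_t$. In the introduction of \cite{CPY} it is pointed out that one does not know whether Chuan's hypotheses can be met with $c_2(\E)=c_2(\hat X)$ and $c_2(\E_t)=c_2(X_t)$, as heterotic string theory requires.

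Our first main theorem produces the smoothing of the pair. For $I\subset\{1,\dots,k\}$, let $X_I$ be the contraction of the curves $C_i$ with $i\in I$, and let $\Lambda_I\subset\Lambda$ consist of the relations among these curves.

\begin{theorem}\label{th:main1}
Let $\E$ be a simple holomorphic vector bundle on $\hat X$ which is trivial on each $C_i$, and let $\mu\le h^1(\End\E)$ be the dimension of its Kuranishi space. Suppose that
\[
\dim\Lambda>\mu .
\]
Then there is a nonempty set $I$, with $\dim\Lambda_I\ge\dim\Lambda-\mu$, such that $X_I$ and the bundle induced on it by $\E$ can be smoothed to a family of pairs $(X_t,\E_t)$.

If moreover $\E$ is stable and the curves $C_i$, $i\in I$, span $H_2(\hat X,\mathbb Q)$, then for small $t\ne0$ the bundle $\E_t$ is stable and admits a HYM metric with respect to every Hermitian metric on $X_t$.
\end{theorem}

The bundle $\E$ is allowed to be obstructed. If $b_2(\hat X)=1$, the hypothesis reads $k\ge\mu+2$, the conclusion gives $|I|\ge k-\mu$, and the spanning condition is automatic. We say that $\E$ \emph{passes through} the transition.

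\begin{corollary}\label{co:main}
\begin{enumerate}
\item[(i)] Let $\hat X$ be a general quintic and let $\E$ be the kernel of a general map $\OO(1)^{\oplus5}\to\OO(5)$. Then $\E$ is stable, $c_2(\E)=c_2(\hat X)$, and $\E$ passes through a conifold transition along $n\ge2550$ lines. The result is a stable HYM bundle on $X_t\cong\#_{101+n}(S^3\times S^3)$ with $c_2(\E_t)=c_2(X_t)$.
\item[(ii)] Let $\hat X$ be a very general quintic, $f:\hat X\to\PP^3$ the projection from a point not on $\hat X$, and $V$ any stable rank two bundle on $\PP^3$ with $c_1(V)=0$. For general $g\in PGL_4$, the bundle $(gf)^*V$ passes through a conifold transition to a stable HYM bundle on a threefold with $b_2=0$.
\end{enumerate}
\end{corollary}

Part (i) answers the question from \cite{CPY}. Part (ii) is a case of Proposition \ref{pr:ambient}, which treats bundles of any rank.

Next we fix the transition and let the bundle vary. The first order term $\kappa$ of a smoothing of $X_0$ determines a relation $\lambda\in\Lambda$. The obstruction to extending $\E$ to first order lies in $H^2(\End\E)=H^1(\End\E)^*$, so it defines a one-form $\eta_\kappa$ on the moduli space. On the other hand, in any family of bundles of degree zero on $C_i$, the members which are nontrivial on $C_i$ form the zero locus of a theta function $\theta_i$, the determinant of the cohomology of $\E|_{C_i}(-1)$. The second main theorem relates the two.

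\begin{theorem}\label{th:main2}
Let $M$ be a smooth open subset of the moduli space of simple bundles on $\hat X$, consisting of bundles which are trivial on each $C_i$. Fix a smoothing $X_t$ of $X_0$, with first order term $\kappa$ and relation $\lambda$.
\begin{enumerate}
\item[(i)] The form $\eta_\kappa$ is holomorphic and closed. In any family in which the bundles jump on the curves, it has logarithmic poles with polar part $\sum\lambda_i\,d\log\theta_i$. If the bundles are the cohomology of complexes with fixed terms and varying maps, then
\begin{equation}\label{eq:master}
\eta_\kappa=\sum_{i=1}^k\lambda_i\,d\log\theta_i .
\end{equation}
\item[(ii)] If $\E\in M$ passes through this smoothing, then $\eta_\kappa$ vanishes at $\E$. Conversely, every isolated zero of $\eta_\kappa$ passes through it.
\item[(iii)] A nondegenerate zero of $\eta_\kappa$ extends uniquely to a family $\E_t$, and $H^1(X_t,\End\E_t)=0$ for small $t\neq0$.
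\end{enumerate}
\end{theorem}

So smoothability of the pair is a critical point condition for the multivalued function $\prod\theta_i^{\lambda_i}$. When the forms $\eta_\kappa$ span the cotangent spaces of $M$, a general transition destroys all the moduli and leaves isolated rigid bundles. Under a further hypothesis their number is an Euler characteristic (Corollary \ref{co:count}).

Here is a case where everything can be computed. A skew form $\beta$ of rank four on $\CC^5$ defines a null-correlation bundle on $\PP(\CC^5/\ker\beta)$. If the point $[\ker\beta]$ is not on the quintic $\hat X$, this bundle pulls back to a stable rank two bundle $\E_\beta$ on $\hat X$. These bundles form a nine-dimensional family.

\begin{theorem}\label{th:main3}
Let $\hat X$ be a general quintic and let $C_1,\dots,C_k$ be any $k\ge2$ of its $2875$ lines, so that $X_t\cong\#_{101+k}(S^3\times S^3)$. Consider the bundles $\E_\beta$ which are trivial on these lines.
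\begin{enumerate}
\item[(i)] If $k\le10$, none of them passes through any smoothing of $X_0$.
\item[(ii)] If $k\ge11$, exactly $\binom{k-2}{9}$ of them pass through each smoothing whose relation $\lambda$ is general. For small $t\ne0$ they give pairwise non-isomorphic, infinitesimally rigid, stable bundles on $X_t$. Each carries an $SU(2)$ HYM connection for every Hermitian metric on $X_t$.
\end{enumerate}
\end{theorem}

For $k=10$ we have $\dim\Lambda=\mu=9$. Hence the inequality in Theorem \ref{th:main1} cannot be weakened, and the smoothability hypothesis of \cite{Ch} does not follow from the other hypotheses made there.

Part of the interest in these questions comes from the Strominger system \cite{St}
\[
F_H\wedge\omega^2=0,\qquad d(\|\Omega\|_\omega\,\omega^2)=0,\qquad
\sqrt{-1}\partial\bar\partial\omega=\frac{\alpha}{4}\big(\tr R_\omega\wedge R_\omega-\tr F_H\wedge F_H\big),
\]
whose last equation forces $c_2(\E)=c_2(X)$. To follow a solution through a transition one must first move the holomorphic bundle, and that is the step treated here. We do not solve the last equation, and we keep Chuan's assumption that the bundle is trivial on the curves. For transitions between K\"ahler threefolds, constructions of bundles have been proposed in the physics literature \cite{CHS}\cite{ABG}.

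Several ideas used below come from elsewhere. That deformations and obstructions on a Calabi-Yau threefold are dual, and are governed by a potential, is the starting point of \cite{DT} and \cite{Cl2}. The use of the Atiyah class to fix heterotic moduli appears in \cite{AGLO}. Our proof of (\ref{eq:master}) is a height pairing computation with the tools of \cite{GS}\cite{BGS}, and heights have been related to nodal degenerations in \cite{BJS}. The functions $\theta_i$ are the worldsheet instanton Pfaffians of \cite{Wi}\cite{BW}. As far as we know, their role in smoothing bundles is new.

The contents of the paper are as follows.

Section 2 collects the facts we need on conifold transitions, deformations of bundles and theta functions.

Section 3 proves Theorem \ref{th:main1} and Corollary \ref{co:main}(ii).

Section 4 computes the form $\eta_\kappa$.

Section 5 completes the proof of Theorem \ref{th:main2} and derives the counting formula.

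Section 6 treats the quintic. Corollary \ref{co:main}(i) and Theorem \ref{th:main3} are proved there.

Section 7 proves a general position statement for lines which is used in Section 6.

\section{Backgrounds}

\subsection{Conifold transitions}

Fix a holomorphic volume form $\Omega$ on $\hat X$, and note that $H^1(\OO_{\hat X})=H^2(\OO_{\hat X})=0$. Put $p_i=\pi(C_i)$ and $U=\hat X\setminus\bigcup C_i=X_0\setminus\{p_1,\dots,p_k\}$. Let $(B,0)$ be the Kuranishi space of $X_0$. Near $p_i$ the Kuranishi family has the form
\[
z_1^2+z_2^2+z_3^2+z_4^2=\tau_i(b)
\]
for a holomorphic function $\tau_i$ on $B$.

\begin{theorem}[\cite{Fr1}, \cite{Ka}, \cite{Ran}, \cite{Ti}]\label{th:Fr}
The germ $B$ is smooth. Restriction to $U$ and contraction with $\Omega$ identify $T_0B$ with $H^1(U,\Omega^2_U)$. The local cohomology sequence of $\bigcup C_i\subset\hat X$ gives an exact sequence
\[
0\to H^1(\hat X,\Omega^2_{\hat X})\to T_0B\xrightarrow{\ \lambda\ }\Lambda\to0,
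\]
and the component $\lambda_i$ is a nonzero multiple of $d\tau_i$.
\end{theorem}

\begin{lemma}\label{lm:phi}
Each $\kappa\in T_0B$ is represented by a $(2,1)$-current $\phi_\kappa$ on $\hat X$ which is smooth on $U$ and satisfies
\begin{equation}\label{eq:phi}
\partial\phi_\kappa=0,\qquad\bar\partial\phi_\kappa=\sum_i\lambda_i(\kappa)\,\delta_{C_i}.
\end{equation}
\end{lemma}

\begin{proof}
The current $\sum\lambda_i\delta_{C_i}$ is exact. By the $\partial\bar\partial$-lemma it equals $\bar\partial\partial u$ for a $(1,1)$-current $u$, which can be taken smooth on $U$ \cite[\S1.2]{GS}. The connecting homomorphism sends $[\partial u]\in H^1(U,\Omega^2_U)$ to $\lambda$; this fixes our sign convention. So $\kappa-[\partial u]$ is the class of a harmonic form $\phi_0$ on $\hat X$. Take $\phi_\kappa=\phi_0+\partial u$.
\end{proof}

A \emph{smoothing} of $X_0$ is a proper flat family $\mathcal X\to\Delta$ over a disk, with central fiber $X_0$ and smooth fibers $X_t$ for $t\ne0$. We always allow $\Delta$ to shrink. By \cite[\S8]{Fr2}, $X_t$ is simply connected, has trivial canonical bundle, and satisfies
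\begin{equation}\label{eq:H2}
H_2(X_t,\mathbb Z)=H_2(\hat X,\mathbb Z)/\langle[C_1],\dots,[C_k]\rangle .
\end{equation}
If the $C_i$ are $k$ lines on a quintic, then $X_t$ is diffeomorphic to $\#_{101+k}(S^3\times S^3)$. A general quintic contains $2875$ lines, and they are disjoint $(-1,-1)$-curves \cite{Katz}. A very general quintic contains arbitrarily large collections of disjoint $(-1,-1)$-curves \cite{Cl1}\cite[\S8]{Fr2}.

\subsection{Bundles which are trivial on the curves}

Let $\bE$ be a bundle on $\hat X\times S$, with $S$ a complex manifold, and suppose it is trivial on $C_i\times\{s\}$. The conormal bundle of this curve is a sum of copies of $\OO(1)$ and $\OO$, so its symmetric powers have no $H^1$. By the theorem on formal functions, a frame of $\bE$ along the curve extends to a neighborhood of it in $\hat X\times S$.

In particular, a bundle $\E$ which is trivial on every $C_i$ is the pullback of the vector bundle $\E_0=\pi_*\E$. Since $R\pi_*\OO_{\hat X}=\OO_{X_0}$, we have
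\[
H^q(X_0,\End\E_0)=H^q(\hat X,\End\E)\quad\text{for all }q.
\]
It follows that $\E$ and $\E_0$ have the same Kuranishi space. By Serre duality, $h^1(\End\E)=h^2(\End\E)$.

We say that $\E$ \emph{passes through} a smoothing $\mathcal X\to\Delta$ if, after a base change $t\mapsto t^n$, the bundle $\E_0$ extends to a vector bundle on the total space. Its restrictions to the fibers are denoted by $\E_t$.

\subsection{Relative Kuranishi spaces}

\begin{lemma}\label{lm:P}
Let $\mathcal X\to(T,0)$ be a deformation of $X_0$ over a smooth germ. Let $\E$ be simple and trivial on the $C_i$, and put $m=h^1(\End\E)$. Then there are a germ $P\subset T\times\CC^m$ and a bundle on $\mathcal X\times_TP$ which is a universal deformation of $\E_0$ over $T$, and which remains universal at nearby points. The ideal of $P$ is generated by $m$ functions.
\end{lemma}

\begin{proof}
Simple sheaves on the fibers of a proper flat map of complex spaces have a relative moduli space, which locally carries universal families \cite{KO}. Let $P$ be its germ at $\E_0$. The fiber $P_0$ over $0\in T$ has embedding dimension $m$, so $P$ embeds in $T\times\CC^m$ over $T$.

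The number of equations is bounded by the usual argument, which we recall. Let $(R,\mathfrak m)$ be the local ring of $T\times\CC^m$, let $a_1,\dots,a_m$ be the coordinates on $\CC^m$, and let $J$ be the ideal of $P$. The obstruction to extending the universal bundle from $R/J$ to $R/\mathfrak mJ$ is a linear map
\[
(J/\mathfrak mJ)^*\to H^2(\End\E).
\]
If it has a kernel, the bundle extends over $R/J'$ for an ideal $J'\subset J$ with $\dim J/J'=1$. Universality then gives an $\OO_T$-algebra section $\sigma$ of $R/J'\to R/J$, and $\sigma(a_j)-a_j\in J/J'$. Every $F\in J$ has $\partial F/\partial a_j(0)=0$, because $P_0$ has embedding dimension $m$. So $F\equiv\sigma(F)=0$ modulo $J'$, which is a contradiction. Hence $\dim J/\mathfrak mJ\le h^2(\End\E)=m$.
\end{proof}

\subsection{Theta functions and Quillen metrics}

Let $\bE$ be a bundle on $\hat X\times S$ of degree zero on the $C_i$, and let $p$ denote the projection to $S$. The bundle $\E_s|_{C_i}(-1)$ has Euler characteristic zero, and it is acyclic exactly when $\E_s|_{C_i}$ is trivial. So the line bundle
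\[
\mathcal L_i=\det Rp_*\big(\bE|_{C_i\times S}(-1)\big)^{-1}
\]
has a canonical section $\theta_i$ \cite{KM}, which vanishes exactly where $\E_s|_{C_i}$ is nontrivial. Let $S^\circ\subset S$ be the set where no $\theta_i$ vanishes.

A \emph{presentation} of $\bE$ is a bounded complex $\bV^\bullet$ of bundles on $\hat X\times S$ which is fiberwise exact outside degree zero and has cohomology $\bE$. For instance, $\bE$ is a presentation of itself. The presentation has \emph{fixed terms} if each $\bV^j$ is pulled back from $\hat X$. In that case $\mathcal L_i$ is the constant line bundle $\bigotimes_j\det R\Gamma(C_i,\bV^j(-1))^{(-1)^{j+1}}$, and $\theta_i$ is a holomorphic function, well defined up to a constant factor.

Give $C_i$ the round metric, and give $\OO(-1)=K_{C_i}^{1/2}$ the induced metric. Hermitian metrics on the $\bV^j$ then determine a smooth Quillen metric $\|\cdot\|_{\bV}$ on $\mathcal L_i$. They also determine the Chern-Weil form $\ch_2(\bV)=\sum(-1)^j\ch_2(\bV^j)$. In the same way a metric $h$ on $\bE$ determines $\|\cdot\|_h$ and $\ch_2(\bE,h)$.

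\begin{proposition}[\cite{BGS}]\label{pr:BGS}
There are a universal constant $c\neq0$ and a smooth $(1,1)$-form $\gamma$ on $\hat X\times S$ such that
\[
\ch_2(\bV)-\ch_2(\bE,h)=\partial\bar\partial\gamma,\qquad
\log\frac{\|\cdot\|_{\bV}^2}{\|\cdot\|_h^2}=c\int_{C_i}\gamma\quad\text{on }\mathcal L_i .
\]
\end{proposition}

Here $\gamma$ is the Bott-Chern form. The second identity is the anomaly formula for exact sequences, applied to the short exact sequences into which $\bV^\bullet$ breaks up. No other term occurs, because $\mathrm{Td}(C_i)\ch(K_{C_i}^{1/2})=1$ as a differential form.

\section{Smoothings of the pair $(X_0,\pi_*\E)$}

\subsection{Proof of the first main theorem}

Apply Lemma \ref{lm:P} to the Kuranishi family over $T=B$, and let $P'$ be an irreducible component of $P$. Since $P$ is defined by $m$ equations in $B\times\CC^m$, Theorem \ref{th:Fr} gives
\begin{equation}\label{eq:lower}
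\dim P'\ge\dim B=h^{2,1}(\hat X)+\dim\Lambda .
\end{equation}
Let $I$ be the set of indices $i$ for which $\tau_i$ does not vanish identically on $P'$. Then $P'$ maps to the subspace $B_I\subset B$ defined by $\tau_j=0$ for $j\notin I$. By Theorem \ref{th:Fr}, the Zariski tangent space of $B_I$ has dimension $h^{2,1}(\hat X)+\dim\Lambda_I$. The fiber of $P'$ over $0$ lies in the Kuranishi space of $\E$. Therefore
\begin{equation}\label{eq:upper}
\dim P'\le h^{2,1}(\hat X)+\dim\Lambda_I+\mu .
\end{equation}
From (\ref{eq:lower}) and (\ref{eq:upper}) we get $\dim\Lambda_I\ge\dim\Lambda-\mu>0$. In particular $I$ is not empty.

As $P'$ is irreducible, $\prod_{i\in I}\tau_i$ defines a proper analytic subset of $P'$. Choose an arc $(\Delta,0)\to(P',0)$ which meets this subset only at $0$. Pulling back, we obtain a deformation of $X_0$ over $\Delta$, together with a bundle extending $\E_0$. The nodes $p_i$ with $i\in I$ are smoothed in this family. For $j\notin I$, a neighborhood of $p_j$ in the total space is the product of $\Delta$ with a neighborhood of $p_j$ in $X_0$. Replace it by the product of $\Delta$ with the corresponding neighborhood of $C_j$ in $\hat X$, and pull the bundle back. This gives a smoothing of $X_I$ over which the bundle induced by $\E$ extends.

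The rest of Theorem \ref{th:main1} is the next proposition, applied to the curves $C_i$ with $i\in I$.

\begin{proposition}\label{pr:stable}
Suppose that the $C_i$ span $H_2(\hat X,\mathbb Q)$. Let $\E$ be a stable bundle of rank $r$ which is trivial on the $C_i$, and suppose $\E_0$ extends to a bundle $\tilde\E$ on a smoothing $q:\mathcal X\to\Delta$. Then for small $t\ne0$ the bundle $\E_t$ has no coherent subsheaf of rank $l$ with $0<l<r$. For every Hermitian metric $\omega$ on $X_t$ there is a metric $H$ on $\E_t$ with $F_H\wedge\omega^2=0$.
\end{proposition}

\begin{proof}
The hypotheses give $c_1(\E)=0$. By (\ref{eq:H2}) and simple connectivity, $H^2(X_t,\mathbb Z)=0$. By semicontinuity, $H^1(X_t,\OO)=0$. So every line bundle on $X_t$ is trivial. A subsheaf of $\E_t$ of rank $l$ therefore gives a nonzero section of $\Lambda^l\E_t$ which is decomposable at each point.

Suppose that such sections $\sigma_n$ exist on $X_{t_n}$, with $t_n\to0$ and $l$ fixed. The sheaf $\mathcal K=q_*\Lambda^l\tilde\E$ is torsion-free on $\Delta$, so it is free near $0$. Its fiber at a small $t\ne0$ is $H^0(X_t,\Lambda^l\E_t)$, and its fiber at $0$ injects into $H^0(X_0,\Lambda^l\E_0)$. Normalize $\sigma_n$ to have length one in a frame of $\mathcal K$, and pass to a convergent subsequence. The limit is a nonzero section of $\Lambda^l\E_0$. It is decomposable on $U$, since decomposability is a closed condition.

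Let $\sigma$ be its pullback to $\hat X$, and put $\mathcal F=\ker(\sigma\wedge\cdot:\E\to\Lambda^{l+1}\E)$. This subsheaf has rank $l$, and $\sigma$ is a nonzero section of $\det\mathcal F$. So $\deg\mathcal F\ge0$, which contradicts the stability of $\E$.

Thus $\E_t$ is stable of degree zero for every Gauduchon metric. By the theorem of Li and Yau \cite{LY}, the equation $F_H\wedge\omega^2=0$ can be solved for every such metric. This equation depends only on the conformal class of $\omega$, and each conformal class contains a Gauduchon metric.
\end{proof}

\rem The inequality $\dim\Lambda_I\ge\dim\Lambda-\mu$ implies $k-|I|\le\mu+b_2(\hat X)$. So the spanning condition in Theorem \ref{th:main1} holds whenever the curves still span after any $\mu+b_2(\hat X)$ of them are removed.

\subsection{Bundles pulled back from projective space}

\begin{proposition}\label{pr:ambient}
Suppose that $b_2(\hat X)=1$ and that $\hat X$ contains arbitrarily many disjoint $(-1,-1)$-curves. Let $f:\hat X\to\PP^n$ be a nonconstant morphism. Let $V$ be an algebraic vector bundle on a Zariski open set containing $f(\hat X)$. Assume that $f^*V$ is stable and that $V$ is trivial on some line in this open set. Then for general $g\in PGL_{n+1}$, the bundle $(gf)^*V$ passes through a conifold transition to a stable HYM bundle on a threefold with $b_2=0$.
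\end{proposition}

\begin{proof}
Put $m=h^1(\End f^*V)$ and choose $m+2$ disjoint $(-1,-1)$-curves. For $g$ in a dense Zariski open set, $(gf)^*V$ is defined and stable, and its endomorphism bundle has $h^1\le m$. By Theorem \ref{th:main1}, it remains to show that $(gf)^*V$ is trivial on a given rational curve $C$ for general $g$. This condition is Zariski open, so it suffices to find one such $g$.

Let $\ell$ be a line on which $V$ is trivial. Choose a linear subspace $L$ of codimension two which misses $\ell$ and $f(C)$. Write $\CC^{n+1}$ as the sum of the subspaces corresponding to $\ell$ and $L$, and let $g_\epsilon$ act on the summands by $1$ and $\epsilon$. The maps $g_\epsilon f|_C$ form a holomorphic family for $\epsilon\in\CC$. For $\epsilon=0$ the image lies in $\ell$, so the pullback of $V$ is trivial. It is then trivial for small $\epsilon\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:main}(ii)]
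By the Grauert-M\"ulich theorem \cite{OSS}, $V$ is trivial on a general line. For the projection of a quintic we have
\begin{equation}\label{eq:push}
f_*\OO_{\hat X}=\bigoplus_{j=0}^4\OO_{\PP^3}(-j).
\end{equation}
Hence $H^0(f^*V)=\bigoplus_j H^0(V(-j))=0$. Since $\operatorname{Pic}\hat X$ is generated by $\OO(1)$, the bundle $f^*V$ is stable. Now apply Proposition \ref{pr:ambient}.
\end{proof}

\section{The obstruction one-form}

In this section we prove Theorem \ref{th:main2}(i). For $\kappa\in T_0B$, let $X_\kappa$ be the corresponding deformation of $X_0$ over $\CC[\epsilon]/(\epsilon^2)$. For a bundle $\E$ which is trivial on the $C_i$, let
\[
\ob_\kappa(\E)\in H^2(X_0,\End\E_0)=H^2(\hat X,\End\E)
\]
be the obstruction to extending $\E_0$ over $X_\kappa$. We write $\langle b,a\rangle=\int_{\hat X}\Omega\wedge\tr(b\wedge a)$ for the Serre pairing.

\begin{lemma}\label{lm:ob}
Let $h$ be a metric on $\E$ whose curvature $F_h$ vanishes near the curves. Then for every $a\in H^1(\hat X,\End\E)$ we have, up to a universal sign,
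\[
\langle\ob_\kappa(\E),a\rangle=\int_U\phi_\kappa\wedge\tr(F_h\wedge a).
\]
\end{lemma}

\begin{proof}
On $U$ write $\phi_\kappa=\nu\lrcorner\,\Omega$, where $\nu$ is a Kodaira-Spencer form. The obstruction to extending $\E|_U$ is the product of the Kodaira-Spencer class with the Atiyah class, that is, $\pm[\nu\lrcorner F_h]$. The form $\nu\lrcorner F_h$ has compact support in $U$, so it also defines a class in $H^2(\hat X,\End\E)$. Up to sign, this class and $\ob_\kappa(\E)$ have the same restriction to $U$.

The local rings of $X_0$ at the nodes have depth three. Hence the local cohomology groups $H^2_{\{p_i\}}(\End\E_0)$ vanish \cite[Ch.~II]{BS}, and the restriction map $H^2(X_0,\End\E_0)\to H^2(U,\End\E)$ is injective. So $\ob_\kappa(\E)=\pm[\nu\lrcorner F_h]$ on $\hat X$. Finally, contracting the identity $\Omega\wedge F_h=0$ with $\nu$ gives $\Omega\wedge(\nu\lrcorner F_h)=\pm\phi_\kappa\wedge F_h$.
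\end{proof}

Now let $\bE$ be a bundle on $\hat X\times S$ as in Section 2.4. By Section 2.2, each point of $S^\circ$ has a neighborhood $S'$ such that $\bE$ is trivial on $N\times S'$, where $N$ is a neighborhood of $\bigcup C_i$. Choose a metric $h$ on $\bE$ over $\hat X\times S'$ which is the standard metric in such a trivialization, after shrinking $N$. With $c$ as in Proposition \ref{pr:BGS}, define
\begin{equation}\label{eq:eta}
\eta_\kappa=c\,p_*\big(\phi_\kappa\wedge\ch_2(\bE,h)\big).
\end{equation}
This is a $(1,0)$-form on $S'$.

Let $\mathbf F$ be the curvature of $h$. For $v\in T^{1,0}_sS$, the restriction of $\iota_v\mathbf F$ to $\hat X\times\{s\}$ represents the Kodaira-Spencer class $\operatorname{ks}(v)\in H^1(\End\E_s)$. Since $\iota_v\tr(\mathbf F\wedge\mathbf F)=2\tr(\iota_v\mathbf F\wedge\mathbf F)$, Lemma \ref{lm:ob} gives
\begin{equation}\label{eq:pair}
\eta_\kappa(v)=c'\,\langle\ob_\kappa(\E_s),\operatorname{ks}(v)\rangle
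\end{equation}
for a universal constant $c'\ne0$. Thus $\eta_\kappa$ does not depend on the choices, is defined on all of $S^\circ$, and is the obstruction form of the introduction.

The integrand of (\ref{eq:eta}) is closed and vanishes on $N\times S'$. So $\eta_\kappa$ is closed. Being of type $(1,0)$, it is holomorphic.

\begin{proposition}\label{pr:formula}
Let $\bV^\bullet$ be a presentation of $\bE$, with any smooth Hermitian metrics on its terms. Then on $S^\circ$
\begin{equation}\label{eq:formula}
\eta_\kappa=\sum_i\lambda_i\,\partial\log\|\theta_i\|_{\bV}^2+c\,p_*\big(\phi_\kappa\wedge\ch_2(\bV)\big).
\end{equation}
\end{proposition}

\begin{proof}
Work over $S'$, and let $\gamma$ be as in Proposition \ref{pr:BGS}. The current $\phi_\kappa\wedge\gamma$ has type $(3,2)$, so $p_*(\phi_\kappa\wedge\gamma)=0$. Applying $\bar\partial$ and using (\ref{eq:phi}), we get
\[
p_*(\phi_\kappa\wedge\bar\partial\gamma)=p_*(\bar\partial\phi_\kappa\wedge\gamma)=\sum_i\lambda_i\int_{C_i}\gamma .
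\]
Since $\partial\phi_\kappa=0$, it follows that
\[
p_*(\phi_\kappa\wedge\partial\bar\partial\gamma)=-\partial\,p_*(\phi_\kappa\wedge\bar\partial\gamma)=-\sum_i\lambda_i\,\partial\int_{C_i}\gamma .
\]
By Proposition \ref{pr:BGS}, this says
\[
c\,p_*\big(\phi_\kappa\wedge\ch_2(\bV)\big)-\eta_\kappa=-\sum_i\lambda_i\,\partial\log\frac{\|\theta_i\|^2_{\bV}}{\|\theta_i\|^2_h}.
\]
On $C_i\times S'$ the pair $(\bE,h)$ is the trivial Hermitian bundle. So $\|\theta_i\|_h$ is constant, and (\ref{eq:formula}) follows.
\end{proof}

The last term of (\ref{eq:formula}) is smooth on all of $S$. Taking $\bV^\bullet=\bE$, we see that in local frames of the $\mathcal L_i$ the form $\eta_\kappa-\sum\lambda_i\,d\log\theta_i$ extends smoothly, and hence holomorphically, across the theta divisors.

If $\bV^\bullet$ has fixed terms, choose metrics pulled back from $\hat X$. Then $\ch_2(\bV)$ is pulled back from $\hat X$, so the last term of (\ref{eq:formula}) vanishes. The Quillen metrics are constant, and (\ref{eq:formula}) reduces to (\ref{eq:master}). This proves Theorem \ref{th:main2}(i).

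\section{Bundles which pass through a given smoothing}

Let $M$ be as in Theorem \ref{th:main2}, and put $m=\dim M$. Fix $\E\in M$, and apply Lemma \ref{lm:P} to the given smoothing over $T=\Delta$. The fiber $P_0$ is the germ of $M$ at $\E$. It is smooth of dimension $m=h^1(\End\E)$, so it is all of $\CC^m$. The equations of $P\subset\Delta\times\CC^m$ are therefore divisible by $t$:
\begin{equation}\label{eq:G}
P=\{t\,G_1(t,a)=\dots=t\,G_m(t,a)=0\}.
\end{equation}

\begin{lemma}\label{lm:ideal}
The functions $G_j(0,\cdot)$ generate the ideal of the zero scheme of $\eta_\kappa$ in $(M,\E)$.
\end{lemma}

\begin{proof}
Let $\bE_0$ be the universal bundle on $X_0\times M'$, where $M'$ is a small Stein neighborhood of $\E$. The dimensions of the groups $H^q(\End\E_a)$ are $1,m,m,1$ for all $a\in M'$. By Grauert's theorem, the sheaves $R^qp_*\End\bE_0$ are locally free and commute with base change. The Kodaira-Spencer map and Serre duality identify $R^2p_*\End\bE_0$ with $\Omega^1_{M'}$. The obstruction to extending $\bE_0$ over $X_\kappa\times M'$ is a section of this sheaf, and by (\ref{eq:pair}) it is a nonzero constant multiple of $\eta_\kappa$.

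Let $Z\subset M'$ be an Artinian subscheme supported at $\E$. By base change, $\eta_\kappa$ vanishes on $Z$ if and only if $\bE_0|_{X_0\times Z}$ extends over $X_\kappa\times Z$. By universality, this happens if and only if the inclusion $Z\to P_0$ extends to a map $Z\times\operatorname{Spec}\CC[\epsilon]/(\epsilon^2)\to P$ with $t\mapsto\epsilon$. Any such extension to $\Delta\times\CC^m$ pulls $tG_j$ back to $\epsilon\,G_j(0,\cdot)|_Z$. So the condition is that all $G_j(0,\cdot)$ vanish on $Z$. Two ideals which define the same Artinian subschemes are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}(ii) and (iii)]
The bundle $\E$ passes through the smoothing if and only if $P$ contains an arc through the origin on which $t$ is not identically zero. By (\ref{eq:G}), these are the arcs of this kind in $P^*=\{G_1=\dots=G_m=0\}$. If one exists, then $G(0,0)=0$, and $\eta_\kappa$ vanishes at $\E$ by Lemma \ref{lm:ideal}.

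Suppose conversely that $\E$ is an isolated zero. The germ $P^*$ has dimension at least one, and its intersection with $\{t=0\}$ is a point. So it contains an arc as required.

If the zero is nondegenerate, then $\partial G/\partial a$ is invertible at the origin by Lemma \ref{lm:ideal}. Hence $P^*$ is the graph of a holomorphic map $t\mapsto a(t)$. This gives a unique extension $\E_t$, with no base change. For small $t\ne0$ the fiber $P_t$ is a reduced point. Its Zariski tangent space is $H^1(X_t,\End\E_t)$, which is therefore zero.
\end{proof}

\rem Suppose that $\E$ is a stable nondegenerate zero with $c_1(\E)=0$, and that all $\lambda_i$ are nonzero. Then the family $(X_t,\E_t)$ satisfies the hypotheses of Chuan's theorem \cite{Ch}. So $\E_t$ is HYM for the Fu-Li-Yau metric, whether or not the curves span $H_2$.

\begin{corollary}\label{co:count}
Suppose that the forms $\eta_\kappa$, $\kappa\in T_0B$, span every cotangent space of $M$. Then for almost every $\kappa$, the members of $M$ which pass through a smoothing with first order term $\kappa$ form a discrete set, and they all become infinitesimally rigid.

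Suppose in addition that $M$ is a dense Zariski open subset of a smooth connected closed subvariety $A$ of an algebraic torus, and that the $\eta_\kappa$ are exactly the restrictions of the invariant one-forms. Then for general $\kappa$ the number of these members is $(-1)^{\dim M}\chi(A)$.
\end{corollary}

\begin{proof}
The set $\{(\E,\kappa):\eta_\kappa(\E)=0\}$ is a vector bundle over $M$, and its total space has the same dimension as $T_0B$. If $\kappa$ is a regular value of the projection to $T_0B$, then all zeros of $\eta_\kappa$ are nondegenerate. The first assertion follows from Sard's theorem and Theorem \ref{th:main2}.

In the second case the same construction works over $A$. The part lying over $A\setminus M$ has smaller dimension, so a general $\eta_\kappa$ has no zeros there. A general invariant one-form has exactly $(-1)^{\dim A}\chi(A)$ zeros on $A$ \cite{FK}\cite{Huh}. For hyperplane complements this goes back to Varchenko and to Orlik and Terao \cite{OT}.
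\end{proof}

\section{Bundles over the quintic threefold}

In this section $\hat X=\{Q=0\}\subset\PP(W)$ is a general quintic, where $W=\CC^5$.

\subsection{Anomaly-free bundles of rank four}

Let $g=(g_1,\dots,g_5)$ be general quartics, and define $\E$ by
\begin{equation}\label{eq:monad}
0\to\E\to\OO(1)^{\oplus5}\xrightarrow{\ g\ }\OO(5)\to0 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{co:main}(i)]
If $x$ is the hyperplane class, the total Chern class of $\E$ is $(1+x)^5/(1+5x)$. This is also the total Chern class of $\hat X$.

We check stability. The $g_j$ form a regular sequence in $\CC[W]$, and $Q\notin(g)$. Put $R=\CC[W]/(Q)$ and $\bar R=\CC[W]/(g)$. The space $H^0(\Lambda^l\E)$ consists of the cycles of degree $5l$ in the term $\Lambda^l(R(-4)^{\oplus5})$ of the Koszul complex of $g$. For $l\le3$ there are no boundaries in this degree, since $4(l+1)>5l$. The Koszul homology is $\operatorname{Tor}_l^{\CC[W]}(\bar R,R)$. It vanishes for $l\ge2$. For $l=1$ it is the kernel of $Q:\bar R(-5)\to\bar R$, which is zero in degree $5$. So $H^0(\Lambda^l\E)=0$ for $l=1,2,3$. As $\operatorname{Pic}\hat X$ is generated by $\OO(1)$, the bundle $\E$ is stable.

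The dual of (\ref{eq:monad}) gives $H^1(\E^*(1))=0$, $h^0(\E^*(1))=5$ and $h^0(\E^*(5))=349$. Tensoring (\ref{eq:monad}) with $\E^*$, we obtain the exact sequence
\begin{equation}\label{eq:def}
0\to\CC\to H^0(\E^*(1))^{\oplus5}\to H^0(\E^*(5))\to H^1(\End\E)\to0 .
\end{equation}
Hence $h^1(\End\E)=325$.

On each of the $2875$ lines, the general quartics $g_j$ restrict to a basis of the binary quartics. So $\E(-1)$ has no sections on the line, and $\E$ is trivial there. Theorem \ref{th:main1} now gives a transition along at least $2875-325=2550$ lines. The equality $c_2(\E_t)=c_2(X_t)$ holds because $H^4(X_t,\mathbb Z)=0$.
\end{proof}

\rem These bundles single out a direction for smoothing all $2875$ nodes at once. Let $\mathcal S$ be the tautological bundle on the Grassmannian $G$ of lines. The lines $C_i$ are the simple zeros of the section $s_Q$ of $\operatorname{Sym}^5\mathcal S^*$ defined by $Q$. The theta function $\theta(g)=g_1\wedge\dots\wedge g_5$ is a section of
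\[
\det\operatorname{Sym}^4\mathcal S^*=\OO_G(10)=K_G\otimes\det\operatorname{Sym}^5\mathcal S^* .
\]
Put $\lambda_i(g)=\theta(g)/\det ds_Q$, evaluated at $C_i$. These numbers are nonzero. By the global residue theorem \cite[Ch.~5]{GH}, $\sum\lambda_i(g)=0$ for all $g$. This is the cancellation of worldsheet instantons found by Beasley and Witten \cite{BW}. Here it says that $\lambda(g)$ is a Friedman relation. Its derivative in $g$ is $\sum\lambda_i(g)\,d\log\theta_i=0$, and by (\ref{eq:def}) varying $g$ gives all of $H^1(\End\E)$. So by (\ref{eq:master}), $\E$ extends to first order along every smoothing with relation $\lambda(g)$. We do not know whether this particular extension continues to all orders.

\subsection{Null-correlation bundles}

Let $M'\subset\PP(\Lambda^2W^*)=\PP^9$ be the Zariski open set of forms $\beta$ of rank four with $[\ker\beta]\notin\hat X$. The bundle $\E_\beta$ is the cohomology of the complex
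\begin{equation}\label{eq:null}
\OO(-1)\xrightarrow{\ x\ }(W/\ker\beta)\otimes\OO\xrightarrow{\ \beta(x,\cdot)\ }\OO(1)
\end{equation}
on $\hat X$. It equals $f^*N$, where $f$ is the projection from $[\ker\beta]$ and $N$ is the null-correlation bundle of $\beta$ on $\PP^3$. It is stable, as we saw in Section 3.2.

Locally on $M'$ we may trivialize $W/\ker\beta$, so (\ref{eq:null}) is a presentation with fixed terms. For a line spanned by $w_1$ and $w_2$, write $\ell=w_1\wedge w_2\in\Lambda^2W$. Restrict (\ref{eq:null}) to this line and twist by $\OO(-1)$. The middle term is acyclic, so the theta function is the differential $H^1(\OO(-2))\to H^0(\OO)$ of the hypercohomology spectral sequence. In coordinates $x=uw_1+vw_2$, the \v Cech cocycle $1/uv$ is sent to $w_1/v+w_2/u$, and then to $\pm\beta(x,w_1/v)=\pm\beta(w_2,w_1)$. So up to sign the theta function is the linear form $\beta(\ell)$. By (\ref{eq:master}), for lines $C_i$ with Pl\"ucker vectors $\ell_i$ we have
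\begin{equation}\label{eq:arr}
\eta_\kappa=\sum_{i=1}^k\lambda_i\,d\log\beta(\ell_i),\qquad\sum_{i=1}^k\lambda_i=0 .
\end{equation}
We will show in Proposition \ref{pr:lines} that the Pl\"ucker vectors of any ten lines on $\hat X$ are linearly independent.

\begin{lemma}\label{lm:open}
The map $[\beta]\mapsto\E_\beta$ identifies $M'$ with a smooth open subset of the moduli space of stable bundles on $\hat X$.
\end{lemma}

\begin{proof}
By (\ref{eq:push}), $H^1(\End\E_\beta)=\bigoplus_{j=0}^4H^1(\PP^3,S^2N(-j))$. The bundles $S^2N(-j)$ are irreducible and homogeneous under $Sp_4$, so by Bott's theorem each has cohomology in at most one degree. Since $\ch(S^2N)=3-4x^2$, where $x$ is the hyperplane class, their Euler characteristics for $j=0,\dots,4$ are $-5,-4,0,4,5$. Their $H^3$ vanish, by Serre duality and the stability of $N$. Hence $h^1(\End\E_\beta)=9$.

Given $\beta$, at most nine lines of $\hat X$ satisfy $\beta(\ell)=0$. Choose ten others. For these ten lines the forms (\ref{eq:arr}) span the cotangent space of $\PP^9$ at $[\beta]$. By (\ref{eq:pair}) they vanish on the kernel of the Kodaira-Spencer map. So this map is injective, and therefore bijective.

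It remains to recover $[\beta]$ from $\E_\beta$. The group $H^1(N(j))$ is one-dimensional for $j=-1$ and zero otherwise. By (\ref{eq:push}), $H^1(\E_\beta(-1))$ is then one-dimensional, and the linear forms which annihilate it are those vanishing at $[\ker\beta]$. This determines $f$. The bundle $N$ is the unique indecomposable summand of $f_*\E_\beta=\bigoplus N(-j)$ of degree zero. Its jumping lines determine $[\beta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main3}]
Let $A\subset\PP^9$ be the complement of the $k$ hyperplanes $\beta(\ell_i)=0$, and put $M=A\cap M'$. By (\ref{eq:arr}), $\eta_\kappa$ vanishes at $[\beta]\in M$ if and only if
\begin{equation}\label{eq:crit}
\sum_{i=1}^k\frac{\lambda_i}{\beta(\ell_i)}\,\ell_i=0\quad\text{in }\Lambda^2W .
\end{equation}

(i) If $k\le10$, the $\ell_i$ are independent, and (\ref{eq:crit}) forces $\lambda=0$. Let $P$ be the space of Lemma \ref{lm:P} for $\E_\beta$ over $T=B$. By Theorem \ref{th:Fr}, the kernel of $\kappa\mapsto\ob_\kappa(\E_\beta)$ has dimension $101$. So the Zariski tangent space of $P$ has dimension $101+9$.

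On the other hand, the lines and the bundles (\ref{eq:null}) deform to all nearby quintics. Contracting the lines gives an immersion of a smooth germ of dimension $101+9$ into $P$, and all $\tau_i$ vanish on its image. This image must be all of $P$. So no node is smoothed in any deformation of the pair.

(ii) If $k\ge11$, the map $[\beta]\mapsto[\beta(\ell_1):\dots:\beta(\ell_k)]$ embeds $A$ as a closed subvariety of the torus $(\CC^*)^k/\CC^*$. The forms (\ref{eq:arr}) are the restrictions of the invariant one-forms, and they depend only on $\lambda$. The hyperplanes are in general position, so
\[
\chi(A)=\sum_{j=0}^9(-1)^j\binom{k-1}{j}=-\binom{k-2}{9}.
\]
By Corollary \ref{co:count}, exactly $\binom{k-2}{9}$ bundles pass through the smoothing when $\lambda$ is general, and they become infinitesimally rigid. They are stable and HYM by Proposition \ref{pr:stable}, and their determinants are trivial. There are no nonzero maps between distinct $\E_\beta$. By semicontinuity the same holds for their extensions when $t$ is small, so these are pairwise non-isomorphic.
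\end{proof}

\section{Proposition 7.1}

We now supply the statement about lines that was used above.

\begin{proposition}\label{pr:lines}
On a general quintic threefold, the Pl\"ucker vectors of any ten distinct lines are linearly independent in $\Lambda^2W$.
\end{proposition}

\begin{proof}
Harris \cite{Ha} proved that the monodromy group of the $2875$ lines is the full symmetric group. So over a dense Zariski open set of quintics, the choices of ten ordered distinct lines form an irreducible finite covering. Linear independence is a Zariski open condition on this covering. It is therefore enough to find a nonempty open set of quintics, in the classical topology, whose lines span $\Lambda^2W$.

Let $e_1,\dots,e_5$ be the standard basis of $W$, and let
\[
Q_\psi=\sum_j x_j^5-5\psi\prod_j x_j,\qquad\psi\ne0 .
\]
For $\{a,b,c,d,e\}=\{1,\dots,5\}$ and fifth roots of unity $\zeta$ and $\zeta'$, this quintic contains the line
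\[
u(e_a-\zeta e_b)+v(e_c-\zeta'e_d),\qquad[u:v]\in\PP^1 .
\]
On this line, the derivatives of $Q_\psi$ in $x_b$, $x_d$ and $x_e$ are nonzero multiples of $u^4$, $v^4$ and $u^2v^2$. Their products with $u$ and $v$ form a basis of the binary quintics. So the line is a simple zero of $s_{Q_\psi}$, and by the implicit function theorem it deforms to every nearby quintic. Finally,
\[
\sum_{\zeta,\zeta'}(e_a-\zeta e_b)\wedge(e_c-\zeta'e_d)=25\,e_a\wedge e_c .
\]
Thus these lines span $\Lambda^2W$, and so do their deformations on all nearby quintics.
\end{proof}

\end{document}
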